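\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title[Global classical limit without condensation]{Global classical limit of the dilute Bose gas without a condensation hypothesis}
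\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ bosons in $\R^3$ with a repulsive pair potential $N^{3\beta-1}V(N^\beta x)$, $0<\beta\le1$, and assume only that the initial state has energy $O(N)$. We prove that the one-particle density matrix is close, in trace norm and uniformly for all times, to a statistical mixture of solutions of the Gross-Pitaevskii equation plus a freely moving cloud. We also prove an Egorov theorem for $k$-particle observables which is uniform in time and in the state. Both results follow from an operator norm approximation of the Heisenberg field. The proof uses an $N$-body interaction Morawetz estimate and a dispersive estimate in mixed coordinates. The main new step is a Volterra equation for the pair function, which is solved by transference from the nonlinear Schr\"odinger equation.
\end{abstract}

\maketitle

\section{Introduction}

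We study the evolution of $N$ bosons in $\R^3$ over arbitrarily long times, for initial states of which only the energy is known. The Hamiltonian is
\[
H_N=-\sum_{j=1}^N\Delta_{x_j}+\frac1N\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=N^{3\beta}V(N^\beta x),
\]
where $0<\beta\le1$. The case $\beta=1$ is the Gross-Pitaevskii regime. We assume throughout that
\begin{equation}\label{Vhyp}
V\in C_0^\infty(\R^3)\text{ is radial},\qquad V\ge0,\qquad \partial_rV\le0,\qquad V\not\equiv0 .
\end{equation}
No smallness is required. The corresponding classical equation is
\begin{equation}\label{GP}
i\partial_tu=-\Delta u+c|u|^2u .
\end{equation}
Here $c=\int V$ if $\beta<1$, and $c$ is $8\pi$ times the scattering length of $V$ if $\beta=1$. We write $S(t)$ for the flow of \eqref{GP} on $H^1$, and $U(t)=e^{it\Delta}$. A state is a density matrix $\Gamma$ on $L^2_s(\R^{3N})$. The $k$-particle marginal of $e^{-itH_N}\Gamma e^{itH_N}$, normalized to have trace one, is $\gamma^{(k)}(t)$. Our only assumption on the state is
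\begin{equation}\label{energy}
\Tr H_N\Gamma\le EN .
\end{equation}

Most of the literature concerns completely condensed data, for which $\gamma^{(1)}(0)\to|u\ra\la u|$. For such data, \eqref{GP} was derived for $\beta=1$ by Erd\H os, Schlein and Yau \cite{ESY}; see also \cite{Pickl,BOS,BS,COS}. Convergence uniformly in time was obtained by Pickl \cite{Pickl} under a decay assumption on the solution. Chong, Lee and Sun \cite{CLS} obtained it with rate $N^{-1/2}$ for correlated coherent states with $u\in H^4\cap W^{4,1}$. For $\beta=0$ see \cite{DL,NRS}.

Our starting point is the work of Chong, Grillakis, Machedon and Zhao \cite{CGMZ}, continued in \cite{CDGMZ,Huang}. Under \eqref{Vhyp} they prove estimates, uniform in $t$ and $N$, for the Hartree-Fock-Bogoliubov system, which is the quasi-free approximation to the evolution. They combine an interaction Morawetz estimate with a dispersive estimate in mixed coordinates. We apply these two tools to the exact evolution.

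For general data, two kinds of results on bounded time intervals are known. If the marginals converge, their limit is described by a de Finetti (or Wigner) measure, and this measure is transported by the classical flow; see \cite{AN,Rou}, and \cite{CHPS} for scattering in the limiting hierarchy. Such a limit does not see the particles that leave every compact set of $L^2$. The Egorov theorems of Fr\"ohlich, Graffi and Schwarz \cite{FGS} and of Fr\"ohlich, Knowles and Schwarz \cite{FKS} do apply to all states, but they concern $\beta=0$ and a fixed time.

Condition \eqref{energy} gives no compactness. The gas may contain a thermal cloud, or several condensates far from each other. It may be spread out at $t=0$ and focus at a time depending arbitrarily on $N$. It may also be a superposition of an unbounded number of such states. Our first result describes all of these cases.

\begin{theorem}\label{twofluid}
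For all $E,\eps>0$ there are $N_0$ and $E'$ with the following property. If $N\ge N_0$ and $\Gamma$ satisfies \eqref{energy}, then there are a probability measure $\mu$ on $\{\|u\|_2\le1,\ \|\nabla u\|_2^2\le E'\}$ and a trace class operator $\sigma$, with $0\le\sigma\le\eps$, such that
\[
\sup_{t\in\R}\ \Tr\Big|\gamma^{(1)}(t)-\int|S(t)u\ra\la S(t)u|\,d\mu(u)-U(t)\sigma U(-t)\Big|\le\eps .
\]
\end{theorem}

Thus every state splits into a random condensate, which follows \eqref{GP}, and a cloud with no macroscopically occupied mode, which moves freely. The cloud may carry any fraction of the mass. The second result is an Egorov theorem which covers all marginals.

\begin{theorem}\label{egorov}
For all $E,\eps>0$ and $k\ge1$ there are $\ell$, $C$ and $N_0$ with the following property. Let $t\in\R$, and let $A$ be self-adjoint on $L^2(\R^{3k})$ with $\|A\|\le1$. Then there is an operator $A_t$ on $L^2(\R^{3\ell})$, independent of $N$ and with $\|A_t\|\le C$, such that:

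{\rm (a)} $|\Tr A\gamma^{(k)}(t)-\Tr A_t\gamma^{(\ell)}(0)|\le\eps$ for all $N\ge N_0$ and all states satisfying \eqref{energy};

{\rm (b)} for $\|u\|_2=1$ we have $|\la u^{\otimes\ell},A_tu^{\otimes\ell}\ra|\le3$, and if also $\|\nabla u\|_2^2\le E$, then
\[
\big|\la u^{\otimes\ell},A_tu^{\otimes\ell}\ra-\la(S(t)u)^{\otimes k},A(S(t)u)^{\otimes k}\ra\big|\le\eps .
\]
\end{theorem}

In particular, two sequences of states satisfying \eqref{energy} whose marginals are asymptotically equal at $t=0$ keep this property uniformly in time. We also obtain the following.

\begin{corollary}\label{ensembles}
Let $\Gamma_N$ satisfy \eqref{energy}, and let $\mu_N$ be probability measures on the unit sphere of $L^2$ with $\int\|\nabla u\|_2^2\,d\mu_N\le E$. If
\[
\Tr\Big|\gamma_N^{(k)}(t)-\int|S(t)u\ra\la S(t)u|^{\otimes k}\,d\mu_N(u)\Big|\longrightarrow0
\]
for every $k$ at $t=0$, then this holds for every $k$ uniformly in $t\in\R$.
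\end{corollary}

The measures $\mu_N$ need not be tight. For example, let $\Gamma_N$ be a state with $n_j$ particles in the orbital $e_j$, where the occupation numbers and the orthonormal system depend on $N$ in any way compatible with \eqref{energy}. The corollary applies with $\mu_N$ the law of $\sum(n_j/N)^{1/2}e^{i\theta_j}e_j$, for independent uniform phases $\theta_j$. Indeed, at $t=0$ the two operators correspond to sampling $k$ particles without and with replacement, so they differ by $O(k^2/N)$.

All three statements follow from a theorem about the field operator. Let $\hh=L^2(\R^3)$ and $\F=\bigoplus_{n\le2N}L^2_s(\R^{3n})$. The truncation only serves to make the fields bounded. Let $\N$ be the number operator, and let $H$ act on each sector as the Hamiltonian with pair potential $V_N/N$. With $a_x$ the annihilation operator, put
\[
\psi(x)=N^{-1/2}a_x,\qquad\psi(g)=\int\overline{g(x)}\psi(x)\,dx,\qquad\psi_t=e^{itH}\psi e^{-itH}.
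\]
We regard $\psi_t$ as an operator from $\F$ to $\hh\otimes\F$. For a Schwartz function $g$ and $z=(s,x)\in\R^4$, we write
\[
g^x=g(\cdot-x),\qquad g_z=U(-s)g^x,\qquad\chi_\delta(x)=(2\pi\delta^2)^{-3/2}e^{-|x|^2/2\delta^2}.
\]
Thus $\psi(g_z)$ is the \emph{freely} evolved field near $z$. A \emph{local polynomial} $F(z)$ is a polynomial in finitely many operators $\psi(g_z)$ and $\psi^*(g_z)$, whose coefficients are bounded measurable functions of $s$. Neither the functions $g$ nor the coefficients depend on $N$.

\begin{theorem}\label{field}
For all $E,\eps>0$ there are $\alpha>0$ and a normal ordered local polynomial $F(z)$, each monomial of which has at least one creation operator and at least two annihilation operators, such that the operators
\begin{equation}\label{W}
W_t=\chi_\alpha*\psi+\int_0^t\!\!\int_{\R^3}(\chi_\alpha)_z\otimes F(z)\,dx\,ds
\end{equation}
(the integral is taken weakly) satisfy
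\[
\limsup_{N\to\infty}\ \sup_{t\in\R}\big\|\big(U(-t)\psi_t-W_t\big)\one(H\le EN,\ \N\le N)\big\|\le\eps .
\]
\end{theorem}

\begin{remark}
The proof uses compactness and gives no rate in $N$. It also does not approximate the wave function in norm. For well prepared condensates, the papers quoted above give more precise information.
\end{remark}

We now outline the proof. Near any one point of space-time, the field is asymptotically a solution of \eqref{GP}, determined by the free field near that point. This is not enough, because a collision may be superposed over arbitrarily many points, and errors which are small at each point cannot be summed.

We therefore work with the vector-valued pair function $\Lambda(t,x,y)=\psi_t(x)\psi_t(y)\Psi$, the exact counterpart of the function $\Lambda$ in \cite{CGMZ}. By the Morawetz estimate, its diagonal value $\lambda$ is square integrable over $\R^4$. In the limit it satisfies a \emph{linear} equation $\lambda=\lambda^0+\K\lambda$, where $\lambda^0$ is the free pair function and the coefficients of $\K$ are fields. We invert $1-\K$ on each classical solution, by subdividing time as in \cite{B2,CGMZ}. Such a subdivision is not available for the quantum field, but the bound for the inverse carries over by transference \cite{Cal}. The local errors then multiply a square integrable function, and can be summed.

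\section{Estimates for the pair function}

\subsection{Set-up}
Implicit constants may depend on $V$, $\beta$ and $E$, but not on $N$ or on time. We allow vectors in $\kk\otimes\F$, where $\kk$ is an auxiliary Hilbert space on which $H$ and the fields act trivially. No constant depends on $\kk$. A vector is \emph{admissible} if it lies in the spectral subspace $H\le(E+1)N$. Such vectors are in the domain of every power of $H$, which justifies the computations below. We have
\begin{gather}
\int\|\psi_t(x)\Psi\|^2dx\le2\|\Psi\|^2,\label{mass}\\
\int\|\nabla\psi_t(x)\Psi\|^2dx+\frac12\iint V_N(x-y)\|\Lambda(t,x,y)\|^2dx\,dy=\frac{\la\Psi,H\Psi\ra}N .\label{en}
\end{gather}
Hence, for admissible $\Psi$,
\begin{equation}\label{smear}
\int\|(\psi_t(x)-\psi_t(\chi_\delta^x))\Psi\|^2dx\lesssim\delta^2\|\Psi\|^2 .
\end{equation}
The field equation is
\begin{equation}\label{heis}
i\partial_t\psi_t=-\Delta\psi_t+J_t,\qquad J_t(x)=\int V_N(x-y)\psi_t^*(y)\psi_t(y)\psi_t(x)\,dy .
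\end{equation}
By the dual form of \eqref{mass} and the Cauchy-Schwarz inequality in $x$,
\begin{equation}\label{J}
\|J_t(g)\Psi\|^2\lesssim\iint|g(x)|^2V_N(x-y)\|\Lambda(t,x,y)\|^2dx\,dy\lesssim\|g\|_\infty^2\frac{\la\Psi,H\Psi\ra}N .
\end{equation}
The pair function satisfies
\begin{gather}
i\partial_t\Lambda=\Big(-\Delta_x-\Delta_y+\frac1NV_N(x-y)\Big)\Lambda+\Sigma,\label{pair}\\
\Sigma(t,x,y)=\int\big(V_N(x-w)+V_N(y-w)\big)\psi_t^*(w)\psi_t(w)\Lambda(t,x,y)\,dw .\notag
\end{gather}
Norms of vector-valued functions on $\R^4$ are $L^2$ norms.

\subsection{A priori bounds and basic estimates}
The following estimate is proved in Section \ref{morproof}. Its second part concerns the gas together with one free test particle.

\begin{proposition}\label{mor}
If $\Psi$ is admissible and $h\ge0$ is radial and non-increasing, then
\begin{equation}\label{mor1}
\iiint h(x-y)\|\Lambda(t,x,y)\|^2dt\,dx\,dy\lesssim\|h\|_1\|\Psi\|^2 .
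\end{equation}
If $\Phi\in\hh\otimes\kk\otimes\F$ is admissible and $\Theta(t,x,y)=\psi_t(y)(U(t)\Phi)(x)$, then
\begin{equation}\label{mor2}
\iiint\frac{\|\Theta\|^2+\|(\nabla_x-\nabla_y)\Theta\|^2}{\la x-y\ra^7}\,dt\,dx\,dy\lesssim\|\la\nabla_x\ra\Phi\|^2 .
\end{equation}
\end{proposition}

The next lemma is an operator-valued form of the dispersive estimate in mixed coordinates of \cite{CGMZ}; see also \cite{IO}. It gives decay when $G$ is a Schr\"odinger kernel.

\begin{lemma}\label{mixed}
Let $e(t,X)$ be operators with $\int\|e(t,X)\xi\|^2dX\le2\|\xi\|^2$ for all $t$ and $\xi$. For admissible $\Psi$, the function
\[
I(t,X)=\iint G(x,y,X)V_N(x-y)\psi_t^*(y)e(t,X)\Lambda(t,x,y)\,dx\,dy
\]
satisfies $\|I\|\lesssim\|G\|_\infty\|\Psi\|$.
\end{lemma}

\begin{proof}
As in \eqref{J}, $\|I(t,X)\|^2\lesssim\|G\|_\infty^2\iint V_N\|e(t,X)\Lambda\|^2dx\,dy$. Integrate in $X$, then in $t$, and use \eqref{mor1}.
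\end{proof}

\subsection{Standard techniques}
Take the Fourier transform in the center of mass, and use Plancherel's theorem in $t$ and the Cauchy-Schwarz inequality on spheres. This gives the well-known bound
\begin{equation}\label{collapse}
\iint\|(e^{it(\Delta_x+\Delta_y)}f)(x,x)\|^2dt\,dx\lesssim\big\||\nabla_x-\nabla_y|^{1/2}f\big\|^2
\end{equation}
for $f$ with values in a Hilbert space. In particular, for Schwartz functions $g$ and $g'$,
\begin{equation}\label{collapse2}
\int_{\R^4}\|\la g_z\otimes g'_z,f\ra\|^2dz\le C_{g,g'}\|f\|^2 .
\end{equation}

Let $\phi=\la\nabla\ra^{-2}\psi$. By a \emph{polynomial} we mean a finite sum of finite products of $\phi$, of $\phi^*$, and of bounded operators acting only on auxiliary spaces. Its \emph{size} is a bound for the number of terms, the number of factors, and the norms of the auxiliary operators. The \emph{symbol} $X(u)$ of a polynomial $X$ is obtained by replacing $\psi$ with $u\in\hh$.

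For example, $\psi(g)$ is a polynomial if $g\in H^2$. So are $\chi_\alpha*\psi$ and multiplication by $\psi(g_z)$ on $L^2(\R^4)\otimes\F$. By \eqref{collapse2}, so are the maps
\begin{equation}\label{Zmaps}
\Psi\mapsto\big(\psi(g_z)\psi(g'_z)\Psi\big)_{z\in\R^4},\qquad\Phi\mapsto\big(\psi(g_z)\la g'_z,\Phi\ra\big)_{z\in\R^4},
\end{equation}
where $\Phi\in\hh\otimes\F$. Each term of the integral in \eqref{W} is a map of the first kind, followed by a multiplication operator and by the adjoint of a map of the second kind. Thus $W_t$ is a polynomial, of size bounded uniformly in $t$.

\begin{lemma}\label{poly}
Let $R=(1+H/N)^{-1}$ and let $X$ be a polynomial. The following hold with constants depending only on the size of $X$.

{\rm (a)} $\|[R,X]\|+\|[\N/N,X]\|\lesssim1/N$.

{\rm (b)} If $X$ maps $\F$ to $\F$, there is a bounded operator $B$ on some $\hh^{\otimes\ell}$, determined by the coefficients of $X$, such that
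\[
\Tr\Gamma X=\Tr B\gamma^{(\ell)}+O\big((m+1)/N\big)
\]
for all states $\Gamma$ with $N-m$ particles. For $\|u\|_2=1$, the number $\la u^{\otimes\ell},Bu^{\otimes\ell}\ra$ is the average of $X(e^{i\theta}u)$ over $\theta$.
\end{lemma}

\begin{proof}
The kernel of $\la\nabla\ra^{-2}$ is in $L^2$. So \eqref{heis} and the first inequality in \eqref{J} give $\|[H,\phi]R\|\lesssim1$. Now (a) follows from $[R,\phi]=-N^{-1}R[H,\phi]R$ and $[\N,\phi]=-\phi$.

For (b), put $X$ in normal order. Each commutation of $\phi$ with $\phi^*$ produces a bounded term with a factor $1/N$. Only the terms $(\psi^{\otimes j})^*B_j\psi^{\otimes j}$ have non-zero expectation. We take $B=\sum_jB_j\otimes1$.
\end{proof}

The same bounds give, for $\psi^\#=\psi$ or $\psi^*$,
\begin{equation}\label{lip}
\|(\psi_t^\#(g)-\psi_{t'}^\#(g))R\|\lesssim(|t-t'|+1/N)\|g\|_{H^2}.
\end{equation}

\subsection{The coupling constant}
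There are two natural ways to restrict $\Lambda$ to the diagonal:
\[
\kappa(t,y)=\int V_N(x-y)\Lambda(t,x,y)\,dx,\qquad\lambda_\delta(t,x)=\psi_t(\chi_\delta^x)^2\Psi .
\]
We compare them in a weak norm. This is the only place where the scattering length appears. Let $\|\eta\|_*=\|\partial_t\eta\|+\|\la\nabla\ra^2\eta\|$.

\begin{proposition}\label{coupling}
For admissible unit vectors $\Psi$ and $0<\delta\le1$, we have $\|\kappa\|+\|\lambda_\delta\|\lesssim1$ and
\[
|\la\eta,\kappa-c\lambda_\delta\ra|\lesssim(\delta^{1/2}+o(1))\|\eta\|_* .
\]
Here $o(1)\to0$ as $N\to\infty$ for fixed $\delta$, uniformly in $\Psi$ and $\eta$.
\end{proposition}

\begin{proof}
Let $r=x-y$, $X=(x+y)/2$ and $\Lambda_h(t,X)=\int h(r)\Lambda\,dr$. If $|h|\le h^*$ with $h^*$ radial and non-increasing, then \eqref{mor1} gives $\|\Lambda_h\|\lesssim\|h^*\|_1$. In the same way $\|\kappa\|\lesssim1$. With $\chi=\chi_{\sqrt2\delta}$ we have $\lambda_\delta=\chi_{\delta/\sqrt2}*\Lambda_\chi$, so $\|\lambda_\delta\|\lesssim1$. Moving the translations onto $\eta$, we get
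\[
|\la\eta,\kappa-\Lambda_{V_N}\ra|+|\la\eta,\lambda_\delta-\Lambda_\chi\ra|\lesssim(N^{-\beta}+\delta)\|\nabla\eta\| .
\]

Let $f_N$ solve $(-2\Delta+V_N/N)f_N=0$ with $f_N\to1$ at infinity. Then $0\le f_N\le1$ and $N(1-f_N)=(8\pi|x|)^{-1}*(V_Nf_N)$. The number $c_N=\int V_Nf_N$ equals $c$ if $\beta=1$, and equals $c+O(N^{\beta-1})$ if $\beta<1$. Define
\[
\omega=(8\pi|x|)^{-1}*(V_Nf_N-c_N\chi).
\]
This is the potential of a radial charge of total mass zero. By Newton's theorem, $|\omega(r)|\lesssim|r|^{-1}e^{-|r|^2/8\delta^2}$ for large $N$. Hence $\|\Lambda_\omega\|\lesssim\delta^2$ and $\|\omega\|_2\lesssim\delta^{1/2}$. Moreover,
\[
\Big(-2\Delta+\frac{V_N}N\Big)\omega=V_N-c_N\chi+O\Big(\frac1{N\delta}\Big)V_N .
\]
We multiply \eqref{pair} by $\omega(r)$ and integrate in $r$:
\[
\Lambda_{V_N}-c_N\Lambda_\chi=\big(i\partial_t+\tfrac12\Delta_X\big)\Lambda_\omega-\int\omega(r)\Sigma\,dr+O_{L^2}\Big(\frac1{N\delta}\Big).
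\]
When tested against $\eta$, the first term on the right is $O(\delta^2\|\eta\|_*)$. Up to sign, the second gives
\[
2\int\omega(x-y)V_N(x-w)\big\la\psi_t(w)\eta(t,X),\psi_t(y)\Lambda(t,x,w)\big\ra\,dt\,dx\,dy\,dw .
\]
Apply the Cauchy-Schwarz inequality with weight $V_N$. The factor containing $\Lambda$ is bounded, by \eqref{mass} and \eqref{mor1}. The square of the other factor is at most
\[
\|\omega\|_2^2\|V\|_1\iint\sup_X\|\psi_t(w)\eta(t,X)\|^2dw\,dt\lesssim\delta\,\|\la\nabla\ra^2\eta\|^2,
\]
by Sobolev's inequality in $X$ and \eqref{mass}.
\end{proof}

\section{The classical limit near one point}

\subsection{Set-up}
We use the following known facts about \eqref{GP}.
\begin{enumerate}
\item The equation is globally well posed in $H^1$, and weak solutions in $L^\infty_tH^1$ are unique \cite{Caz}. By uniqueness and Rellich's theorem, $(t,u)\mapsto S(t)u$ is continuous for the weak topology on bounded sets of $H^1$.
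\item $\|S(t)u\|_{L^4(\R^4)}\le C(\|u\|_{H^1})$ \cite{CKSTT}.
\item Let $\Omega_su=U(s)S(-s)u$. The limit $\Omega_\infty u=\lim_{s\to\infty}\Omega_su$ exists in $H^1$, and $\Omega_\infty$ is injective \cite{GV,Caz}.
\end{enumerate}
Let
\[
\BB=\{u:\|u\|_2\le1,\ \|\nabla u\|_2^2\le E\},\qquad\M=\{u:S(t)u\in\BB\text{ for all }t\}.
\]
Both sets are compact and metrizable in the weak topology. The group $\R^4$ acts continuously on $\M$ by $u^{[z]}=(S(s)u)(\cdot+x)$, where $z=(s,x)$.

By Duhamel's formula, $|\la g,\Omega_su-\Omega_\infty u\ra|\lesssim s^{-1/2}\|g\|_1$ on $\M$. Hence $(s,u)\mapsto\Omega_su$ is weakly continuous on $[0,\infty]\times\M$. By (3) and the Stone-Weierstrass theorem,
\begin{equation}\label{SW}
\text{$C[0,\infty]$ and the functions $\la g,\Omega_su\ra$ generate $C([0,\infty]\times\M)$.}
\end{equation}

It is convenient to take all limits in $N$ along a free ultrafilter. The ultraproduct of a sequence of Hilbert spaces consists of the bounded sequences $(\xi_N)$, modulo those with $\lim\|\xi_N\|=0$. It is a Hilbert space, and bounded sequences of operators act on it. We use the same letter for a sequence and for its class.

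In the ultraproduct of the spaces $\kk\otimes\F$, let $\HH(\kk)$ be the joint spectral subspace $R\ge(1+E)^{-1}$, $\N/N\le1$. Its elements are the classes having a representative with $H\le(E+o(1))N$ and $\N\le(1+o(1))N$. We always use such representatives, which are admissible.

By Lemma \ref{poly}(a), sequences of polynomials of bounded size commute with the projections onto these subspaces. So do their conjugates by $e^{it_NH}$, for any $t_N$. By \eqref{smear}, $\psi_{t_N}$ maps $\HH(\kk)$ into $\HH(\hh\otimes\kk)$.

\subsection{The local limit}
\begin{proposition}\label{local}
Let $z_N=(s_N,x_N)$ be any sequence in $\R^4$. There is a unital $*$-representation $\pi$ of $C(\M)$ on $\HH(\kk)$ such that
\[
\psi_{s_N+t}(g^{x_N})=\pi(\la g,S(t)u\ra)
\]
for all $t\in\R$ and all Schwartz $g$. If $s_N\ge0$ and $s=\lim s_N\in[0,\infty]$, then also $\psi(g_{z_N})=\pi(\la g,\Omega_su\ra)$.
\end{proposition}

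\begin{proof}
For the first statement we may assume $z_N=0$, by unitary equivalence. For fixed $t$, the operators $\psi_t(g)$ and their adjoints commute on $\HH(\kk)$. For orthonormal $g_j$,
\begin{equation}\label{bessel}
\sum_j\psi_t^*(g_j)\psi_t(g_j)\le\frac\N N,\qquad\sum_{j,k}\psi_t^*(\partial_kg_j)\psi_t(\partial_kg_j)\le\frac HN .
\end{equation}
So their joint spectrum lies in $\BB$, and $\psi_t(g)=\pi_t(\la g,u\ra)$ for a representation $\pi_t$ of $C(\BB)$. By \eqref{lip}, $\pi_t(G)$ is norm continuous in $t$ for every $G$.

Let $\Psi,\Psi'\in\HH(\kk)$, and let $\varphi\in C_0^\infty(\R)$ be real. In $\int\varphi(t)\la\Psi',J_t(g)\Psi\ra dt$ we replace $g(x)$ by $g(y)$, and $\psi_t^*(y)$ by $\psi_t^*(\chi_\zeta^y)$. By \eqref{en} and \eqref{smear}, the error is $O(N^{-\beta}+\zeta)$. The result is $\la\eta,\kappa\ra$, where
\[
\eta(t,y)=\varphi(t)g(y)\psi_t(\chi_\zeta^y)\Psi',\qquad\|\eta\|_*\le C_\zeta .
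\]
By Proposition \ref{coupling} we may replace $\kappa$ by $c\lambda_\delta$, with error $C_\zeta\delta^{1/2}+o(1)$. The integrand is now a product of smeared fields. By \eqref{lip} it is asymptotically equicontinuous, so the limit in $N$ commutes with the integrals. Letting $\delta\to0$ and then $\zeta\to0$, we obtain
\[
i\partial_t\pi_t(\la g,u\ra)=\pi_t\big(\la g,-\Delta u+c|u|^2u\ra\big).
\]
The function on the right is continuous on $\BB$, by Rellich's theorem. Hence the equation holds in operator norm.

Embed $\BB$ in $\R^\infty$ by means of the Hermite coefficients, and let $\mu_t$ be the spectral measure of $\pi_t$ in a unit vector $\Psi$. By the Leibniz rule and polynomial approximation, $\frac d{dt}\int f\,d\mu_t=\int b\cdot\nabla f\,d\mu_t$ for smooth cylindrical $f$. Here $b$ is the vector field of \eqref{GP}, each component of which is bounded on $\BB$.

We now argue as in \cite{AN,Rou}. The superposition principle \cite[Theorem 7.1]{AT} states that such a family $\mu_t$ consists of the time marginals of a probability measure on integral curves of $b$. These curves stay in $\BB$, so by (1) they are orbits of $S$. Therefore $\mu_t=S(t)_*\mu_0$, and $\mu_0$ is carried by $\M$. Since $\Psi$ is arbitrary, the first statement follows with $\pi=\pi_0$.

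If $s<\infty$, the second statement follows from the first, with $t=-s$, and \eqref{lip}. If $s=\infty$, we use $\partial_t\psi_t(U(t)f)=-iJ_t(U(t)f)$ and \eqref{J}. They show that on $\HH(\kk)$
\[
\big\|\psi_{s_N-T}(U(-T)g^{x_N})-\psi(g_{z_N})\big\|\lesssim\|g\|_1\int_T^\infty\tau^{-3/2}d\tau .
\]
The first operator is $\pi(\la g,\Omega_Tu\ra)$, and we let $T\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{field}}

We will construct $W_t$, independently of the ultrafilter, so that
\begin{equation}\label{goal}
\|(U(-t_N)\psi_{t_N}-W_{t_N})\Psi\|\le\eps\|\Psi\|\qquad\text{for all }\Psi\in\HH(\kk)
\end{equation}
and all sequences $t_N$. This implies the theorem. By time reversal we may assume $t_N\ge0$.

\subsection{Transference}
Elements of $\HH(L^2(\R^4)\otimes\kk)$ are sequences of functions $\xi_N(z)$ with values in $\kk\otimes\F$. Let $p(z)$, $z=(s,x)$, be a polynomial in finitely many operators $\psi_{s+t}^\#(g^x)$. Let $p(u)$ be obtained by replacing $\psi_{s+t}(g^x)$ with $\la g,S(t)u\ra$. Then multiplication by $p(z)$ has norm at most $\max_\M|p(u)|$. Otherwise, suitable points $z_N$ and the normalized vectors $\xi_N(z_N)$ would contradict Proposition \ref{local}.

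Hence there is a representation $\pi$ of $C(\M)$ on this space for which $\pi(\la g,S(t)u\ra)$ is multiplication by $\psi_{s+t}(g^x)$. The translations $T_z\xi=\xi(\cdot-z)$ satisfy
\begin{equation}\label{cov}
T_{-z}\pi(G)T_z=\pi\big(G(u^{[z]})\big).
\end{equation}
The same argument, using the second part of Proposition \ref{local} and \eqref{SW}, shows the following. For $G\in C(\M)$ and $\vartheta>0$ there is a local polynomial $P$, depending only on $G$ and $\vartheta$, such that
\begin{equation}\label{free}
\|(\pi(G)-P(z))\one_{s>0}\|\le\vartheta .
\end{equation}

Let $\X\subset\HH(L^2(\R^4)\otimes\kk)$ be the closed subspace defined by
\[
\lim_{h\to0}\lim_N\sup_{|z|\le h}\|T_z\xi_N-\xi_N\|=0 .
\]
Let $\Pi$ be the orthogonal projection of the whole ultraproduct onto $\X$. By mollification, the sequences with $\|\xi_N\|_*$ bounded are dense in $\X$. Such sequences are bounded in $L^\infty_tL^2_x$. So $\X$ is invariant under multiplication by indicator functions of time intervals, which may depend on $N$. It is also invariant under $T_z$ and, by \eqref{lip}, under $\pi$.

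A kernel $k\in L^1(\R^4;C(\M))$ defines an operator on $\X$, and a family of operators on $L^2(\R^4)$ indexed by $u\in\M$:
\[
\Op(k)=\int\pi(k(z,\cdot))T_z\,dz,\qquad(K_uf)(w)=\int k(z,u^{[w]})f(w-z)\,dz .
\]
The kernels used below are products of an integrable function of $z$ and of factors $\la g,S(t)u\ra$ or their conjugates, with $g$ and $t$ depending continuously on $z$. For such a kernel, substitution of the fields gives an operator for each $N$. On $\X$, these operators and their adjoints represent $\Op(k)$ and $\Op(k)^*$. Indeed, by \eqref{lip} and the definition of $\X$, the integrals can be replaced by Riemann sums.

\begin{lemma}\label{transfer}
$\|\Op(k)\|\le\sup_{u\in\M}\|K_u\|$.
\end{lemma}

\begin{proof}
We follow \cite{Cal}. By the spectral theorem for $\pi$, the operator
\[
(\widetilde Kf)(w)=\int\pi\big(k(z,u^{[w]})\big)f(w-z)\,dz
\]
has norm at most $\sup_u\|K_u\|$ on $L^2(\R^4;\X)$. Apply it to $f(w)=\varphi(w)T_{-w}\xi$, where $\varphi$ is the $L^2$-normalized indicator function of a cube. By \eqref{cov}, the result differs from $\varphi(w)T_{-w}\Op(k)\xi$ by at most
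\[
\|\xi\|\int\|k(z,\cdot)\|_\infty\|\varphi(\cdot-z)-\varphi\|_2\,dz .
\]
This tends to zero as the cube grows.
\end{proof}

Let $\mathfrak A$ be the closure of the set of families $(K_u)$ in the norm $\sup_u\|K_u\|$. It is a Banach algebra. By \eqref{cov} and the lemma, $\Op$ extends to a contractive homomorphism on $\mathfrak A$.

\subsection{The Volterra equation}
Write $u(s)=S(s)u$. For $\delta,\zeta,T>0$ define
\begin{multline*}
(\K_u^{\delta,\zeta,T}f)(t)=-2ic\int_{t-T}^t\Big(\chi_\delta*U(t-s)\big[\overline{\chi_\zeta*u(s)}\,f(s)\big]\Big)\\
\times\big(\chi_\delta*U(t-s)u(s)\big)\,ds .
\end{multline*}
This family is given by a kernel of the type just described. Let $\K_u$ be the same expression with $T=\infty$ and without the convolutions. The following statement concerns only \eqref{GP}, and is proved in the appendix.

\begin{proposition}\label{volterra}
As $\delta,\zeta\to0$ and $T\to\infty$, we have $\K^{\delta,\zeta,T}\to\K$ in $\mathfrak A$. Moreover, $\sup_u\|\K_u^m\|\le1/2$ for some $m$. Hence $(1-\K)^{-1}\in1+\mathfrak A$.
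\end{proposition}

Let $\Psi\in\HH(\kk)$ be a unit vector. For the rest of this section, all pair functions are set equal to zero for $t<0$. Define
\[
\lambda=c^{-1}\Pi\kappa,\qquad\lambda_\delta^0(z)=\psi((\chi_\delta)_z)^2\Psi .
\]
By Proposition \ref{coupling}, $\Pi\lambda_\delta\to\lambda$ weakly in $\X$ as $\delta\to0$.

By \eqref{collapse2} and Lemma \ref{poly}(a), $\lambda^0_\delta\in\X$, with a modulus of continuity under translations depending only on $\delta$. We have $1-e^{-\delta^2(|p|^2+|q|^2)/2}\lesssim\delta^{1/2}(|p|+|q|)^{1/2}$. Hence \eqref{collapse} and \eqref{en} show that $\lambda^0=\lim_{\delta\to0}\lambda_\delta^0$ exists, and that
\begin{equation}\label{l0}
\|\lambda^0-\lambda_\delta^0\|\lesssim\delta^{1/2}.
\end{equation}

The next lemma will be used twice. Let $G_\tau=U(-\tau)\chi_\delta$. Let $e=e(t,s,X)$ be operators with $\int\|e\,\xi\|^2dX\le2\|\xi\|^2$. For $t>0$ put
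\begin{align*}
I(t,X)&=\int_0^t\!\!\iint\overline{G_{t-s}(x-X)}\,V_N(x-y)\psi_s^*(y)\,e\,\Lambda(s,x,y)\,dx\,dy\,ds,\\
I^{\zeta,T}(t,X)&=\int_{t-T}^t\int\overline{G_{t-s}(y-X)}\,\psi_s^*(\chi_\zeta^y)\,e\,\kappa(s,y)\,dy\,ds .
\end{align*}

\begin{lemma}\label{cubic}
In the ultraproduct, $\|\Pi(I-I^{\zeta,T})\|\le CT^{-1/2}+C_{\delta,T}\,\zeta$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{mixed} for each fixed $\tau=t-s$. Since $\|G_\tau\|_\infty\lesssim\tau^{-3/2}$, the range $\tau>T$ contributes $O(T^{-1/2})$. For $\tau\le T$, replacing $G_\tau(x-X)$ by $G_\tau(y-X)$ costs $C_{\delta,T}N^{-\beta}$. The pairing of the resulting expression with $\eta\in\X$ is
\[
\int_0^Td\tau\iiint\overline{G_\tau(y-X)}\,\big\la\psi_s(y)\eta(s+\tau,X),\,e\,\kappa(s,y)\big\ra\,ds\,dX\,dy .
\]
By the Cauchy-Schwarz inequality and \eqref{smear}, replacing $\psi_s(y)$ by $\psi_s(\chi_\zeta^y)$ costs $C_{\delta,T}\,\zeta\|\eta\|$.
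\end{proof}

\begin{theorem}\label{pairthm}
We have $\lambda=\lambda^0+\Op(\K)\lambda$.

Consequently, for every $\mathcal A\in\mathbb C+\mathfrak A$ and $\vartheta>0$ there is a local polynomial $Q$, each monomial of which ends with two annihilation operators, such that
\[
\|\one_{s>0}(\Op(\mathcal A)\lambda-Q(z)\Psi)\|\le\vartheta .
\]
The polynomial does not depend on $\Psi$, on $\kk$, or on the ultrafilter.
\end{theorem}

\begin{proof}
Duhamel's formula for \eqref{pair} gives
\[
\lambda_\delta=\lambda_\delta^0-2iI-\frac iN\int_0^t\la G^X_{t-s}\otimes G^X_{t-s},V_N\Lambda(s)\ra\,ds,
\]
where $I$ is defined with $e=\psi_s(G_{t-s}^X)$. The Gaussian $G_\tau\otimes G_\tau$ is the product of two factors. One is a function of $x-y$, bounded by $C_\delta\la\tau\ra^{-3/2}$. The other is a function of $(x+y)/2$, with bounded Fourier transform. So by \eqref{mor1} the last term has norm at most $C_\delta/N$.

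Testing against $\eta\in\X$ and moving the operator onto $\eta$, we find $-2i\,\Pi I^{\zeta,T}=\Op(\K^{\delta,\zeta,T})\lambda$. By Lemma \ref{cubic},
\[
\|\Pi\lambda_\delta-\lambda_\delta^0-\Op(\K^{\delta,\zeta,T})\lambda\|\le CT^{-1/2}+C_{\delta,T}\,\zeta .
\]
The equation follows by letting $\zeta\to0$, then $T\to\infty$, then $\delta\to0$.

Thus $\Op(\mathcal A)\lambda=\Op(\mathcal A(1-\K)^{-1})\lambda^0$. We now make four approximations, each uniform in $\Psi$. First, replace $\lambda^0$ by $\lambda^0_\delta$, using \eqref{l0}. Second, replace $\mathcal A(1-\K)^{-1}$ by a constant plus the family given by a finite sum $\sum k_i(z)G_i(u)$, with $k_i\in C_0^\infty$ and $G_i\in C(\M)$. Third, replace each $k_i*\lambda^0_\delta$ by a finite combination of translates of $\lambda^0_\delta$. Each translate has the form $\one_{s>s_0}\psi(g_z)^2\Psi$. Finally, replace $\pi(G_i)$ by a local polynomial, using \eqref{free}.
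\end{proof}

\subsection{End of the proof}
Choose $\alpha$ so that the operator $\psi_t-\chi_\alpha*\psi_t$ has norm at most $\eps/2$ on admissible vectors; this is possible by \eqref{smear}. Both $\chi_\alpha*U(-t_N)\psi_{t_N}\Psi$ and $W_{t_N}\Psi$ lie in $\HH(\hh\otimes\kk)$. So it suffices to test their difference against a unit vector $\Phi$ of that space.

Write $\Phi(z)=\la(\chi_\alpha)_z,\Phi\ra$ and $\Theta(s,x,y)=\psi_s(y)\Phi(s,x)$. By \eqref{heis},
\begin{equation}\label{duh}
\la\Phi,\chi_\alpha*(U(-t_N)\psi_{t_N}-\psi)\Psi\ra=-i\int_0^{t_N}\!\!\iint V_N(x-y)\la\Theta,\Lambda\ra\,dx\,dy\,ds .
\end{equation}
Apply \eqref{mor2} to $\chi_\alpha*\Phi$ and to its derivatives, and use Sobolev's inequality in $r=x-y$. This gives, for $j=0,1$, every multi-index $\nu$ and every $r$,
\begin{equation}\label{theta}
\|(\partial_x^\nu\nabla_y^j\Theta)(s,y+r,y)\|_{L^2(ds\,dy)}\le C_{\alpha,\nu}\la r\ra^{7/2}.
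\end{equation}
Put $\theta_\delta(s,x)=\psi_s(\chi_\delta^x)\Phi(s,x)$ for $s>0$. By \eqref{theta}, the right side of \eqref{duh} equals
\[
-i\la\theta_\delta,\one_{s<t_N}\kappa\ra+O_\alpha(N^{-\beta}+\delta).
\]
We fix $\delta$ so that this error is small compared with $\eps$.

We claim that $\theta_\delta\in\X$. By \eqref{theta}, $\psi_s(g^x)\Phi(s,x)$ is bounded in $L^2$ for each Schwartz $g$, also with derivatives on $\Phi$. The function $J_s(\chi_\delta^x)\Phi(s,x)$ is bounded as well. This follows from Lemma \ref{mixed}, applied to the vector $\Phi$ with $e=\la(\chi_\alpha)_z,\cdot\,\ra$. So the first derivatives of $\theta_\delta$, before the cutoff in time, are bounded in $L^2$.

By the same bounds, and since $[R,\psi_s(g)]=-N^{-1}R[H,\psi_s(g)]R$, the map $\Phi\mapsto\theta_\delta$ commutes with $R$ up to $O(1/N)$ on admissible vectors. It lowers $\N$ by one. Hence $\theta_\delta\in\HH(L^2(\R^4)\otimes\kk)$, and the claim follows. Therefore \eqref{duh} equals, up to a small error,
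\begin{equation}\label{main}
-ic\la\theta_\delta,\one_{s<t_N}\lambda\ra .
\end{equation}

Next, Duhamel's formula for \eqref{heis} gives $\theta_\delta(z)=\psi((\chi_\delta)_z)\Phi(z)-iI(z)$. Now $I$ is built from the pair function of $\Phi$, with $e=\la(\chi_\alpha)_{(t,X)},\cdot\,\ra$. Let $\lambda^\Phi$ be the vector $\lambda$ associated with $\Phi$. Define $\mathcal D\in\mathfrak A$ by
\[
(\mathcal D_uf)(t)=-ic\int_{t-T}^t\chi_\delta*U(t-s)\big[\overline{\chi_\zeta*u(s)}\,f(s)\big]\,ds .
\]
Multiplication by $e$ or $e^*$ is bounded and respects the spaces $\X$, because $z\mapsto(\chi_\alpha)_z$ is bounded and Lipschitz in $L^2$. So Lemma \ref{cubic} gives
\[
\|\theta_\delta-\one_{s>0}\psi((\chi_\delta)_z)\Phi(z)-e\Op(\mathcal D)\lambda^\Phi\|\le CT^{-1/2}+C_{\delta,T}\,\zeta .
\]
We choose $T$ large and $\zeta$ small, and apply Theorem \ref{pairthm} to $\Op(\mathcal D)\lambda^\Phi$. It follows that $\theta_\delta$ is as close as we wish to $Q'(z)\Phi(z)$. Here $Q'$ is a local polynomial whose monomials end with an annihilation operator.

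Finally, we apply Theorem \ref{pairthm} with $\mathcal A=1$ and $\vartheta$ sufficiently small, to replace $\lambda$ by $Q(z)\Psi$. Then \eqref{main} becomes
\[
\int_0^{t_N}\!\!\int\la\Phi(z),F(z)\Psi\ra\,dx\,ds,\qquad F=-ic\,Q'^*Q .
\]
Each monomial of $F$ starts with a creation operator and ends with two annihilation operators. Normal ordering of the factors in between costs $O(1/N)$, since the maps \eqref{Zmaps} are bounded. This proves \eqref{goal}, and Theorem \ref{field}.\qed

\section{Proofs of Theorem \ref{egorov} and Corollary \ref{ensembles}}

We first identify the symbol of $W_t$.

\begin{lemma}\label{symbol}
Let $W_t$ satisfy \eqref{goal}. If $\|u\|_2\le1$ and $\|\nabla u\|_2^2+\frac12\|V\|_1\|u\|_4^4<E$, then $\|S(t)u-U(t)W_t(u)\|_2\le\eps$ for all $t$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the class of the coherent states with mean $\sqrt Nu$, truncated to $\F$. Every polynomial $X$ satisfies $X\Xi=X(u)\otimes\Xi$. The mean energy per particle is less than $E$. So by Markov's inequality, the projection $\Xi'$ of $\Xi$ onto $\HH(\mathbb C)$ is not zero. Polynomials commute with this projection, so $X\Xi'=X(u)\otimes\Xi'$. In particular, the spectral measure of $\Xi'$ in Proposition \ref{local}, with $z_N=0$, is concentrated at $u$. Thus $\psi_t(g)\Xi'=\la g,S(t)u\ra\Xi'$. Now apply \eqref{goal} to $\Xi'$.
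\end{proof}

\begin{proof}[Proof of Theorem \ref{egorov}]
Take $W_t$ and the spaces $\HH$ for a large energy $E_1$ and a small accuracy $\eps_1$. Let $Y=U(t)W_t$ and $X=(Y^{\otimes k})^*AY^{\otimes k}$, where $Y^{\otimes k}$ denotes $k$ successive applications of $Y$. The size of the polynomial $X$ is bounded independently of $t$ and $A$. Let $M\ge2$ be a bound for $\|X\|$, and for $|X(u)|$ on the unit ball. Choose a real polynomial $q$ with $|q|\le3$ on $[-M,M]$ and $|q(x)-x|\le\eps_1$ on $[-2,2]$. Let $A_t$ be the operator associated with $q(X)$ by Lemma \ref{poly}(b). Then (b) follows from Lemma \ref{symbol}.

For (a), we allow $t$, $A$ and the state to depend on $N$. The operators $\psi_t$ and $Y$ map $\HH(\kk)$ to $\HH(\hh\otimes\kk)$, the first with norm at most $1$. By \eqref{goal},
\[
\big|\la\Psi,X\Psi\ra-\la\psi_t^{\otimes k}\Psi,A\psi_t^{\otimes k}\Psi\ra\big|\le C_k\eps_1\|\Psi\|^2\qquad\text{on }\HH(\kk).
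\]
Thus $X$ has norm at most $2$ on this reducing subspace, and the same estimate holds for $q(X)$.

Now let $\Psi\in\kk\otimes\F$ be a purification of a state satisfying \eqref{energy}. Its component in $H>E_1N$ has norm at most $(E/E_1)^{1/2}$. Since $\|q(X)\|\le3$, we get
\[
\lim_N|\Tr A\gamma^{(k)}(t)-\Tr A_t\gamma^{(\ell)}(0)|\le C_k\big(\eps_1+(E/E_1)^{1/2}\big).
\]
The right side is less than $\eps$ for suitable $E_1$ and $\eps_1$. The ultrafilter is arbitrary, so (a) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ensembles}]
Apply Theorem \ref{egorov} with $E/\eps$ in place of $E$. By hypothesis, $\Tr A_t\gamma_N^{(\ell)}(0)-\int\la u^{\otimes\ell},A_tu^{\otimes\ell}\ra\,d\mu_N\to0$, uniformly in $t$ and $A$. The set $\|\nabla u\|_2^2>E/\eps$ has measure at most $\eps$. So (a) and (b) bound the trace norm by $6\eps+o(1)$, uniformly in $t$.
\end{proof}

\section{Proof of Theorem \ref{twofluid}}

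\subsection{Set-up}
By a spectral cutoff and convexity, and after increasing $E$, we may assume that the state is an $N$-particle vector $\Psi$ with $H\le EN$. Take $W_t$ for accuracy $\eps$, and for an energy so large that Lemma \ref{symbol} applies to all $u\in\BB$. Constants depending on this choice are denoted by $C_W$.

Let $\mathcal C$ be the convex set of curves
\[
t\mapsto\int|S(t)u\ra\la S(t)u|\,d\mu+U(t)\sigma U(-t),\qquad\mu(\BB)=1,\quad0\le\sigma\le\eps .
\]
For a state $\Gamma$ on $\F$, define $\widetilde\gamma(t)$ by $\Tr A\widetilde\gamma(t)=\Tr\Gamma\,W_t^*U(-t)AU(t)W_t$. Let $d(\Gamma)$ be the distance from $\widetilde\gamma$ to $\mathcal C$ in the norm $\sup_t\Tr|\cdot|$. The function $d$ is convex, continuous and bounded by $C_W$. By \eqref{goal}, it suffices to prove $\lim d(\Psi)\lesssim\eps$. This statement no longer involves the interacting evolution.

We may assume that the finitely many functions $g$ occurring in $F$ are orthonormal. Let $p_z$ be the projection onto the span of the corresponding $g_z$. Put
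\[
n(z)=\sum_g\psi^*(g_z)\psi(g_z),\quad b(z)=\big(\psi(g_z)\psi(g'_z)\big)_{g,g'},\quad\rho_\Gamma(D)=\int_D\Tr\Gamma\,b^*(z)b(z)\,dz .
\]
By \eqref{collapse2}, $\int p_z\otimes p_z\,dz\le1/c_0$ for some $c_0>0$. Let $W_t^D$ be the integral in \eqref{W}, restricted to $z\in D$. Since the second map in \eqref{Zmaps} is bounded, we have
\begin{equation}\label{WD}
\Tr\Gamma\,(W_t^D)^*W_t^D\le C_W\rho_\Gamma(D),\qquad\|W_t^D(u)\|^2\le C_W\int_D\|p_zu\|^4dz
\end{equation}
for $\|u\|_2\le1$.

\subsection{Locating the collisions}
We first show that pairs collide essentially only where the gas is dense.

\begin{lemma}\label{dilute}
Uniformly for unit vectors $\xi$ with $\N\le N$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\int\|\one(n(z)\le\delta)\,b(z)\xi\|^2dz=0 .
\]
\end{lemma}

\begin{proof}
Each component of $b\xi$ has the form $Z\psi\xi$, where $Z$ is the second map in \eqref{Zmaps}. So it suffices to estimate $\one_\delta ZZ^*\one_\delta$, where $\one_\delta=\one(n(z)\le\delta,\ \N\le N)$. The kernel of $ZZ^*$ is $\la g'_z,g'_{z'}\ra\psi(g_z)\psi^*(g_{z'})$. Since $\|\one_\delta\psi(g_z)\|^2\le\delta+1/N$, the range $|s-s'|\le T$ contributes at most $C_T(\delta+1/N)$.

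In the range $|s-s'|>T$ we put the kernel in normal order. The commutator contributes $C_T/N$, by \eqref{collapse2}. The quadratic form of the remaining term is at most
\[
C_W\iint_{|s-s'|>T}|s-s'|^{-3/2}\|\psi(g_{z'})\eta(z)\|\,\|\psi(g_z)\eta(z')\|\,dz\,dz'\le C_WT^{-1/2}\|\eta\|^2 .
\]
Here we used the Cauchy-Schwarz inequality in $(x,x')$ and \eqref{mass}.
\end{proof}

Next we find the dense regions by measuring a few particles. Conditioning on such measurements is a known device in the theory of de Finetti theorems \cite{BH}. On each of $m$ disjoint pairs of particles, perform the measurement which gives the outcome $z$ with operator density $c_0\,p_z\otimes p_z$, and otherwise gives no outcome. Let $D$ be the union of the unit balls around the outcomes. Let $\Gamma'$ be the conditional state of the other $N-2m$ particles, and let $\mathbb E$ denote the average over the results.

\begin{lemma}\label{locate}
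$\lim_{m\to\infty}\limsup_{N\to\infty}\mathbb E\,\rho_{\Gamma'}(\R^4\setminus D)=0$.
\end{lemma}

\begin{proof}
Let $Y_z=c_0\int_{|z'-z|<1}p_{z'}\otimes p_{z'}\,dz'$, so that $0\le Y_z\le1$. Let $y(z)=c_0\int_{|z'-z|<1}b^*(z')b(z')\,dz'$. Then
\begin{align*}
\mathbb E\int_{z\notin D}\Tr\Gamma'\,b^*(z)y(z)b(z)\,dz&\le\int\big\la\Psi,(1-Y_z)^{\otimes m}\otimes Y_z\otimes p_z^{\otimes2}\,\Psi\big\ra\,dz\\
&\le\frac1{c_0(m+1)} .
\end{align*}
The last step uses the symmetry of $\Psi$: the $m+1$ products with one factor $Y_z$ and $m$ factors $1-Y_z$ have sum at most $1$.

For $h>0$ we have $n(z)\le C_W|z-z'|+h+h^{-1}n(z')^2$. Also $n^2=b^*b+n/N$. Averaging over $|z'-z|<h$, with $h=\delta^2$, gives
\[
\one(n(z)>\delta)\le\delta^{-1}n(z)\le C_W\delta+C_{W,\delta}\big(y(z)+1/N\big).
\]
This controls the part of $\rho_{\Gamma'}$ where $n(z)>\delta$. Lemma \ref{dilute} controls the rest.
\end{proof}

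Fix $\vartheta>0$, and take $m$ large. The state $\mathbb E\,\Gamma'$ has the same marginals as $\Psi$. By Lemma \ref{poly}(b) and convexity, $d(\Psi)\le\mathbb E\,d(\Gamma')+o(1)$. Since $\psi^{\otimes2m}\Psi\in\HH(\hh^{\otimes2m})$, the state $\mathbb E\,\Gamma'$ gives probability $1-o(1)$ to $H\le(E+o(1))N$.

By Markov's inequality, we can therefore select one result of the measurement for each $N$, with the following properties. A purification $\Psi'$ of $\Gamma'$ lies in $\HH(\kk)$, and
\begin{equation}\label{select}
\lim\rho_{\Psi'}(\R^4\setminus D)\le\vartheta,\qquad\lim d(\Psi)\le\lim d(\Psi')+C_W\vartheta .
\end{equation}
The set $D$ depends on $N$, but its measure is bounded.

\subsection{Construction of the measure}
The following is a weak de Finetti argument, as in \cite{AN,LNR}, but in a basis which depends on $N$. Let $\gamma_N=\sum_j\nu_{j,N}|e_{j,N}\ra\la e_{j,N}|$ be the one-particle operator of $\Psi'$, defined by $\Tr A\gamma_N=\la\psi\Psi',A\psi\Psi'\ra$. We order the eigenvalues decreasingly and put $\nu_j=\lim\nu_{j,N}$.

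In the ultraproduct, the operators $\psi(e_{j,N})$ are normal and commute on the subspace $\N/N\le1$. Their joint distribution in $\Psi'$ is a probability measure $\mu$ on the unit ball of $\ell^2$, with covariance $\operatorname{diag}(\nu_j)$. Let $\iota_Nv=\sum v_je_{j,N}$, and let $\mu_N$ be the image of $\mu$ under $\iota_N$. We need four properties.

\smallskip
(i) \emph{The expectation in $\Psi'$ of a fixed polynomial in finitely many $\psi^\#(f_N)$ differs by $o(1)$ from the $\mu_N$-integral of its symbol, uniformly for bounded $f_N$.}

This is true by definition if the $f_N$ lie in the span of the first $j$ eigenvectors. If $f_N$ is orthogonal to that span, then $\|\psi(f_N)\Psi'\|^2$ and $\int|\la f_N,u\ra|^2d\mu_N$ are both $O(1/j)$.

\smallskip
(ii) \emph{In trace norm, $\gamma_N=\int|u\ra\la u|\,d\mu_N+\sigma_N+o(1)$, where $\sigma_N\ge0$ and $\|\sigma_N\|\to0$.}

Take $\sigma_N=\sum(\nu_{j,N}-\nu_j)_+|e_{j,N}\ra\la e_{j,N}|$.

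\smallskip
(iii) \emph{$\int\operatorname{dist}_{L^2}(u,\BB)\,d\mu_N\to0$.}

Let $v$ be in the support of $\mu$, and $u_N=\iota_Nv$. If $\nu_j=0$ then $v_j=0$, and if $\nu_j>0$ then $e_{j,N}$ is bounded in $H^1$. Hence $\lim_N\|u_N-\chi_\delta*u_N\|_2\to0$ as $\delta\to0$.

Let $h_k$ be the normalization of $\chi_\delta*\partial_ku_N$, omitting those $k$ for which this function tends to zero. As in \eqref{bessel}, $\sum_k\psi^*(\partial_kh_k)\psi(\partial_kh_k)\le E$ on $\HH(\kk)$. By (i), $\lim\sum_k|\la\partial_kh_k,\iota_Nv'\ra|^2\le E$ for $\mu$-almost every $v'$. By continuity this holds for $v'=v$. Since $|\la\partial_kh_k,u_N\ra|\ge\|\chi_\delta*\partial_ku_N\|_2$, we get $\lim\|\nabla\chi_\delta*u_N\|_2^2\le E$.

Thus $\operatorname{dist}(\iota_Nv,\BB)\to0$. These functions of $v$ are uniformly Lipschitz and $\mu$ is tight, so we may integrate.

\smallskip
(iv) \emph{$\lim\int\!\int_{z\notin D}\|p_zu\|^4dz\,d\mu_N\le\vartheta$.}

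Let $D'$ be the set of $z$ such that $\|p_ze_{i,N}\|>j^{-2}$ for some $i\le j$. For fixed $j$ its measure is bounded. By (i) and \eqref{select}, $D'\setminus D$ contributes at most $\vartheta$. For $z\notin D'$ we have $\|p_z\iota_Nv\|\le1/j+(\sum_{i>j}|v_i|^2)^{1/2}$. By Strichartz's inequality, $\int\|p_zu\|^{10/3}dz\le C_W$. So the contribution of the complement of $D'$ tends to zero as $j\to\infty$.

\smallskip
We can now finish. Let $t_N$ be arbitrary, and let $A_N$ be self-adjoint with $\|A_N\|\le1$. In $\la W_{t_N}\Psi',A_NW_{t_N}\Psi'\ra$ we replace $W_{t_N}$ by $\chi_\alpha*\psi+W^D_{t_N}$. By \eqref{WD} and \eqref{select}, the error is at most $C_W\vartheta^{1/2}$.

After expanding, the term without $W^D$ is computed by (ii). The other terms are integrals, over $D$ or $D\times D$, of expectations of the kind considered in (i). So they equal their classical counterparts up to $o(1)$. In the classical expression we remove the restriction to $D$, using \eqref{WD} and (iv). Since $t_N$ and $A_N$ are arbitrary,
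\[
\lim_N\sup_t\Tr\Big|U(-t)\widetilde\gamma(t)U(t)-\int|W_t(u)\ra\la W_t(u)|\,d\mu_N-\sigma'_N\Big|\le C_W\vartheta^{1/2},
\]
where $\sigma'_N=(\chi_\alpha*)\,\sigma_N\,(\chi_\alpha*)$.

The map $u\mapsto W_t(u)$ is Lipschitz on the unit ball, uniformly in $t$. By (iii), we may replace $\mu_N$ by its image under the nearest point projection onto $\BB$. Lemma \ref{symbol} then gives $\lim d(\Psi')\le C\eps+C_W\vartheta^{1/2}$. We combine this with \eqref{select} and let $\vartheta\to0$.\qed

\section{Proof of Proposition \ref{mor}}\label{morproof}

The positivity used here goes back to Lavine \cite{Lav}. Interaction Morawetz estimates for the $N$-body equation were obtained by Grillakis and Margetis \cite{GM}. We give the proof because we need uniformity in the potential, and also the test particle.

It suffices to consider one sector, with $n\le2N$ particles. Let $\mathcal W$ be the total potential, and let $\Psi(t)$ be the solution of the Schr\"odinger equation. For a smooth real function $A$ whose derivatives of positive order are bounded,
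\[
\frac d{dt}\,2\operatorname{Im}\la\Psi,\nabla A\cdot\nabla\Psi\ra=4\la\nabla\Psi,(\nabla^2A)\nabla\Psi\ra-\la\Psi,(\Delta^2A)\Psi\ra-2\la\Psi,(\nabla A\cdot\nabla\mathcal W)\Psi\ra .
\]
For $L>0$ let $a(x)=(L^2+|x|^2)^{1/2}$. Then
\[
|\nabla a|\le1,\qquad\nabla^2a\ge L^2a^{-3},\qquad-\Delta^2a=15L^4a^{-7}.
\]
Take $A=\sum_{i<j}a(x_i-x_j)$. We have
\[
\nabla A\cdot\nabla\mathcal W=\frac1N\sum_{k<l}\sum_j\nabla V_N(x_k-x_l)\cdot\big(\nabla a(x_k-x_j)-\nabla a(x_l-x_j)\big)\le0,
\]
because $a$ is convex and $\nabla V_N(x)$ is a non-positive multiple of $x$. So all three terms on the right of the identity are non-negative. Also
\[
|\la\Psi,\nabla A\cdot\nabla\Psi\ra|\le n^{3/2}\|\Psi\|\la\Psi,H\Psi\ra^{1/2}\lesssim N^2\|\Psi\|^2 .
\]
We integrate in time and divide by $N^2$. This gives \eqref{mor1} for $h=L^{-3}\one_{|x|\le L}$, uniformly in $L$. A general $h$ is a positive superposition of such functions.

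For \eqref{mor2}, apply the identity to $e^{it(\Delta_x-H)}\Phi$, with $A=\sum_ja(x_j-x)$ and $L=1$. Now
\[
\nabla A\cdot\nabla\mathcal W=\frac1N\sum_{k<l}\nabla V_N(x_k-x_l)\cdot\big(\nabla a(x_k-x)-\nabla a(x_l-x)\big)\le0,
\]
and the boundary terms are $O(N\|\la\nabla_x\ra\Phi\|^2)$. After division by $N$, the first two terms on the right give \eqref{mor2}.\qed

\section{Appendix: Proof of Proposition \ref{volterra}}

For $p\ge2$, H\"older's inequality and the dispersive estimate give
\begin{equation}\label{Kp}
\|U(\tau)(\bar vf)\cdot U(\tau)v'\|_2\lesssim\tau^{-3/p}\|v\|_p\|U(\tau)v'\|_p\|f\|_2 .
\end{equation}
The same bound holds with the Gaussian convolutions inserted. With $p=2$, it shows that the range $t-s>T$ contributes $O(T^{-1/2})$ to the norm of each of our operators. For $t-s\le T$ we use $p=4$ and $H^{3/4}\subset L^4$. In particular, $\K_u$ is bounded uniformly in $u\in\M$.

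To prove convergence we may therefore fix $T$. By \eqref{Kp} with $p=4$, we may remove the two convolutions acting directly on $u$, and replace $u$ by its part $u_M$ with frequencies at most $M$. The error is $O(T^{1/4}(\zeta^{1/4}+\delta^{1/4}+M^{-1/4}))$.

It remains to remove the convolution acting on $h=\overline{u_M(s)}f(s)$, where $\|h\|_2\le C_M\|f(s)\|_2$. Let $L\ge4M$. For the part $h_{>L}$ of $h$ with frequencies larger than $L$, we use Bourgain's bilinear estimate \cite{B1} in its three-dimensional form:
\[
\|U(\tau)h_{>L}\cdot U(\tau)u_M(s)\|_{L^2(\R^4)}\lesssim ML^{-1/2}\|h\|_2 .
\]
(It follows from the Cauchy-Schwarz inequality. The relevant part of the sphere $|q|^2+|P-q|^2=\text{const}$ has area $O(M^2)$, and the gradient of the left side is $\gtrsim L$ there.) On frequencies at most $L$, the multiplier of $1-\chi_\delta*$ is $O(\delta^2L^2)$. By the Cauchy-Schwarz inequality in $s\in[t-T,t]$, the resulting error in operator norm is at most $C_{M,T}(L^{-1/2}+\delta^2L^2)$. This proves the convergence.

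For the second statement, let $\vartheta>0$. By the $L^4$ bound, we can divide $\R$ into at most $j_0$ intervals, on each of which $\|u\|_{L^4_{t,x}}\le\vartheta$. The number $j_0$ depends only on $\vartheta$, $E$ and $c$. On each interval $\|u\|_{L^8_tL^4_x}\lesssim\vartheta^{1/2}$, since $u$ is bounded in $L^\infty_tL^4_x$.

With respect to this division, $\K_u$ is block lower triangular. We estimate the diagonal blocks by \eqref{Kp} and Young's inequality, using $\|\tau^{-3/4}\|_{L^{8/7}(0,T)}\lesssim T^{1/8}$. Their norms are at most
\[
C\big(T^{-1/2}+T^{1/8}\vartheta^{1/2}\big)\le\frac12
\]
for suitable $T$ and $\vartheta$. A product containing $j_0$ strictly triangular factors vanishes. Hence
\[
\|\K_u^m\|\le\sum_{j<j_0}\binom mj2^{-(m-j)}C^j ,
\]
which tends to zero as $m\to\infty$, uniformly in $u$.\qed

\end{document}
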